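# Optimal integer weights for approximating halfspaces, and a sharp robust Chow theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the size of the integer weights needed, in the worst case, to approximate a halfspace on $\{\pm1\}^n$ with error $\varepsilon$ is
$$\sqrt n\,(1/\varepsilon)^{\frac12\log_2\log_2(1/\varepsilon)+O(1)}\qquad(n\ge\log_2(1/\varepsilon)).$$
We also show that accuracy $\varepsilon^{\frac12\log_2\log_2(1/\varepsilon)+O(1)}$ in the Chow parameters is necessary and sufficient to determine a halfspace up to error $\varepsilon$. In both problems the best previous exponent was $O(\log^2(1/\varepsilon))$, due to De, Diakonikolas, Feldman and Servedio. One step of the proof resembles the method that Freixas and Kurz used for weighted games with few types of voters. Our types come from a new inverse Littlewood–Offord theorem with polynomial bounds and no exceptional coordinates.

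## 1. Introduction

Throughout, $\log=\log_2$ and $\|\cdot\|$ is the Euclidean norm. Points of a cube are uniformly distributed. All implied constants, and all constants $C$, are absolute.

For $x\in\{\pm1\}^n$ put $\bar x=(1,x)$. A *halfspace*, or weighted majority function, is a function $f(x)=\operatorname{sign}(w\cdot\bar x)$, where $\operatorname{sign}0=1$. For $f,g:\{\pm1\}^n\to[-1,1]$ put
$$d(f,g)=\tfrac12\mathbb E|f-g|,\qquad \chi(g)=\mathbb E[g(x)\bar x].$$
The entries of $\chi(g)$ are the *Chow parameters* of $g$. Chow's theorem says that a halfspace is determined by its Chow parameters. We study two quantities.

* $W(n,\varepsilon)$ is the least $W$ such that every halfspace on $\{\pm1\}^n$ is within distance $\varepsilon$ of some $\operatorname{sign}(v\cdot\bar x)$ with $v\in\mathbb Z^{n+1}$ and $\max_{1\le i\le n}|v_i|\le W$.
* $\delta(\varepsilon)$ is the infimum of $\|\chi(f)-\chi(g)\|$ over all $n$, all halfspaces $f$, and all $g:\{\pm1\}^n\to[-1,1]$ with $d(f,g)\ge\varepsilon$.

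### Previous results

For exact representation, weights of size $n^{n/2}2^{O(n)}$ suffice [14], and weights of size $n^{n/2}2^{-O(n)}$ can be necessary [10, 1].

For approximation, Servedio [18] proved $W(n,\varepsilon)\le\sqrt n\,2^{\tilde O(1/\varepsilon^2)}$. Diakonikolas and Servedio [4] proved $W(n,\varepsilon)\le n^{3/2}2^{\tilde O(1/\varepsilon^{2/3})}$. Robust versions of Chow's theorem were given by Goldberg [6], with dependence on $n$, and by O'Donnell and Servedio [16], without it.

To my knowledge, the best bounds are those of De, Diakonikolas, Feldman and Servedio [3]:
$$\max\{\Omega(\sqrt n),\,(1/\varepsilon)^{\Omega(\log\log(1/\varepsilon))}\}\le W(n,\varepsilon)\le\sqrt n\,(1/\varepsilon)^{O(\log^2(1/\varepsilon))},$$
$$\varepsilon^{O(\log^2(1/\varepsilon))}\le\delta(\varepsilon)\le\varepsilon^{\Omega(\log\log(1/\varepsilon))}.$$
The lower bound on $W$ comes from [10, 6, 18].

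### New results

We close both gaps up to a factor polynomial in $1/\varepsilon$.

**Theorem 1.** For all integers $n\ge k\ge6$,
$$2^{-Ck}k^{k/2}\sqrt n\le W(n,2^{-k})\le 2^{Ck}k^{k/2}\sqrt n .$$
The upper bound holds for all $n,k\ge1$, and even for the Euclidean norm of $v$.

**Theorem 2.** For all integers $k\ge1$,
$$2^{-Ck}k^{-k/2}\le\delta(2^{-k})\le2^{Ck}k^{-k/2}.$$
The upper bound is witnessed by a Boolean function $g$.

The formulas in the abstract follow by monotonicity in $\varepsilon$. Both theorems rest on the next two results. The zero lattice is allowed and has determinant $1$.

**Theorem 3 (inverse theorem).** Let $k\ge1$, $w\in\mathbb R^N$ and $\theta\in\mathbb R$. Suppose that $\Pr[|w\cdot y-\theta|\le1]\ge2^{-k}$ for $y\in\{\pm1\}^N$. Then there is a lattice $L\subseteq\mathbb Z^N$ with
$$\operatorname{rank}L\le Ck,\qquad\det L\le2^{Ck},\qquad\operatorname{dist}(w,\operatorname{span}L)\le2^{Ck}.$$

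The inverse theorems of Tao–Vu [20] and Nguyen–Vu [15] concern probabilities $N^{-O(1)}$ and discard some coordinates. We need a statement that has no dependence on $N$ and discards none.

Let $\operatorname{clip}(t)$ be the point of $[-1,1]$ nearest to $t$.

**Theorem 4 (weight reduction).** Let $k\ge1$ and $\ell\ge k+1$. Suppose that $w\in\mathbb R^N$ satisfies $\Pr[|w\cdot y|\le1]\ge2^{-k}$. Then there is $u\in\mathbb R^N$ with
$$\|u\|\le2^{Ck}k^{k/2}\sqrt\ell,\qquad\Pr[\operatorname{clip}(u\cdot y)\ne\operatorname{clip}(w\cdot y)]\le2^{-\ell}.$$

### Method

For a game with $t$ classes of equivalent voters, Freixas and Kurz [5] replace each coalition by its *type*, the vector in $\mathbb Z^t$ that counts its members in each class. They take a vertex of the polyhedron of feasible weights in this small space. They then control the vertex through the lattice arithmetic of the types whose constraints are tight. The bounds so obtained are governed by the dimension $t$ of the type space. Vertex arguments in the full space go back to [14] and were used for approximation in [4].

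Our vertex step is similar, but a general halfspace has no equivalent voters. We let the type of $y$ be $Ay$, for an arbitrary integer matrix $A$. Theorem 3 provides such a matrix with $O(k)$ rows and small Gram determinant. We then take a vertex in type space and bound it by counting the lattice points near its tight types.

## 2. Quoted results

**(A) Balog–Szemerédi–Gowers** (see [19, §2.5]). Let $S$ be a finite subset of an abelian group and let $K\ge2$. Suppose that $s_1+s_2=s_3+s_4$ has at least $|S|^3/K$ solutions in $S$. Then some $S'\subseteq S$ has $|S'|\ge K^{-C}|S|$ and $|S'+S'|\le K^C|S'|$.

**(B) Weak polynomial Freiman–Ruzsa theorem** (Gowers, Green, Manners and Tao [7, Theorem 1.3], using [8]). Let $S\subseteq\mathbb Z^d$ be finite, with $|S+S|\le K|S|$ and $K\ge2$. Then some $S'\subseteq S$ with $|S'|\ge K^{-C}|S|$ has affine dimension at most $C\log K$. The constant does not depend on $d$.

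**(C) Covering radius of stable lattices.** A lattice is *stable* if it has determinant $1$ and all its sublattices have determinant at least $1$. Every stable lattice of rank $r$ has covering radius at most $C_1\sqrt r$, where $C_1$ is absolute. This combines two results. Regev and Stephens-Davidowitz [17, Theorem 6.7] bound the radius by $O(\sqrt r)$ times the supremum of the isotropic constants of symmetric convex bodies. Klartag and Lehec [13] proved that this supremum is finite.

**(D) Large exact weights** (Alon and Vu [1], extending Håstad [10]). For each $m\ge1$ there is a nonconstant halfspace $\varphi_m$ on $\{\pm1\}^m$ with the following property. Every $v\in\mathbb Z^{m+1}$ with $\varphi_m(x)\,v\cdot\bar x>0$ for all $x$ has $\max_{i\ge1}|v_i|\ge m^{m/2}2^{-O(m)}$.

We also use Hoeffding's inequality, $\Pr[|e\cdot y|\ge s]\le2\exp(-s^2/(2\|e\|^2))$.

## 3. Finding the types

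For a lattice $\Lambda$ put $\rho(\Lambda)=\sum_{p\in\Lambda}e^{-\pi\|p\|^2}$. Let $\tau(\Lambda)$ be the least determinant of a sublattice of any rank, including rank zero. Such minima are attained, because the determinants of rank-$r$ sublattices are lengths of vectors in the lattice $\bigwedge^r\Lambda$.

The following lemma is a reverse Minkowski inequality, proved by the method of [17]. The Voronoi cell estimate is from [2].

**Lemma 5.** There is an absolute constant $C_0$ such that $\rho(\Lambda)\le C_0^{\,d}/\tau(\Lambda)$ for every lattice $\Lambda$ of rank $d$.

*Proof.* Put $C_0=e^{\pi C_1^2}$. First let $\Lambda_0$ be stable of rank $r$, and let $0<\alpha\le1$. The Voronoi cell $V$ of $\alpha\Lambda_0$ is symmetric and has volume $\alpha^r$. By (C), it lies in the ball of radius $C_1\sqrt r$. Hence
$$1=\sum_{p\in\alpha\Lambda_0}\int_Ve^{-\pi\|p+x\|^2}dx=\sum_{p\in\alpha\Lambda_0}e^{-\pi\|p\|^2}\int_Ve^{-\pi\|x\|^2}\cosh(2\pi p\cdot x)\,dx\ge\rho(\alpha\Lambda_0)\,\alpha^rC_0^{-r}.$$
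Since $\rho(\alpha\Lambda_0)$ decreases with $\alpha$, for every $\alpha>0$ we have
$$\rho(\alpha\Lambda_0)\le C_0^r/\min(1,\alpha^r).\tag{1}$$

Now use induction on $d$; the case $d=0$ is trivial. Choose a nonzero sublattice $\Lambda_1$, of rank $r$, that minimizes $\alpha=(\det\Lambda_1)^{1/r}$. By minimality, $\Lambda_1=\Lambda\cap\operatorname{span}\Lambda_1$ and $\alpha^{-1}\Lambda_1$ is stable.

Let $\Lambda/\Lambda_1$ be the projection of $\Lambda$ orthogonally to $\Lambda_1$. By Poisson summation, translating a lattice does not increase its Gaussian mass. Summing over the cosets of $\Lambda_1$ gives
$$\rho(\Lambda)\le\rho(\Lambda_1)\,\rho(\Lambda/\Lambda_1).$$
Every sublattice of $\Lambda/\Lambda_1$ has determinant $\det\Lambda'/\det\Lambda_1$ for some $\Lambda'$ with $\Lambda_1\subseteq\Lambda'\subseteq\Lambda$. Thus $\alpha^r\tau(\Lambda/\Lambda_1)\ge\tau(\Lambda)$. If $\alpha>1$, all these ratios are at least $1$, so $\tau(\Lambda/\Lambda_1)=1\ge\tau(\Lambda)$. In either case
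$$\min(1,\alpha^r)\,\tau(\Lambda/\Lambda_1)\ge\tau(\Lambda).$$
Together with (1) and the induction hypothesis, this proves the lemma. ∎

### Proof of Theorem 3

**Step 1: many multiples of $w$ are near $\mathbb Z^N$.** This step is the standard argument of Esseen and Halász [9]. The function
$$\int_{-1}^1(1-|t|)e^{i\pi ts}\,dt=\Big(\frac{\sin(\pi s/2)}{\pi s/2}\Big)^2$$
is nonnegative, and it is at least $4/\pi^2$ for $|s|\le1$. Put $s=w\cdot y-\theta$ and take expectations. Since $|\cos\pi a|\le\exp(-\operatorname{dist}(a,\mathbb Z)^2)$, we get
$$2^{-k-3}\le\int_0^1\prod_i|\cos\pi tw_i|\,dt\le\int_0^1\exp\big(-\operatorname{dist}(tw,\mathbb Z^N)^2\big)\,dt.$$
So the set of $t\in[0,1)$ with $\operatorname{dist}(tw,\mathbb Z^N)^2\le k+4$ has measure at least $2^{-k-4}$.

Let $Q>\|w\|$ be an integer, to be fixed in Step 3. No implied constant will depend on $Q$. Put $R=\sqrt{k+4}+1$ and
$$J=\{j\in\{0,\dots,Q-1\}:\operatorname{dist}(jw/Q,\mathbb Z^N)\le R\}.$$
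For each $t$ in the set above, $\lfloor tQ\rfloor\in J$. Hence $|J|\ge2^{-k-4}Q$. For $j\in J$ write
$$jw/Q=z_j+\xi_j,\qquad z_j\in\mathbb Z^N,\quad\xi_j\in[-\tfrac12,\tfrac12]^N,\quad\|\xi_j\|\le R.$$
Let $S=\{(j,z_j):j\in J\}\subseteq\mathbb Z^{1+N}$.

**Step 2: a large part of $S$ has dimension $O(k)$.** Put $\beta=16R^2=O(k)$ and $B_j=\{i:|\xi_{j,i}|\ge1/4\}$. Then $|B_j|\le\beta$. Let $p_i$ be the fraction of $j\in J$ with $i\in B_j$, so that $\sum_ip_i\le\beta$. For a set $I$ of coordinates put $p(I)=\prod_{i\in I}p_i$.

For independent uniform $j,j'\in J$,
$$\mathbb E\ln\frac1{p(B_j\cap B_{j'})}=\sum_{i:\,p_i>0}p_i^2\ln\frac1{p_i}\le\sum_ip_i\le\beta.$$
Call $(j,j')$ *good* if $p(B_j\cap B_{j'})\ge e^{-2\beta}$. By Markov's inequality, at least half of all pairs are good. Also $\sum_Ip(I)=\prod_i(1+p_i)\le e^\beta$. So at most $e^{3\beta}$ different sets $B_j\cap B_{j'}$ arise from good pairs.

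Fix values $s=j+j'$ and $I=B_j\cap B_{j'}$ that occur for some pair. We count the possible vectors
$$\zeta=\xi_j+\xi_{j'}=sw/Q-(z_j+z_{j'}).$$
Let $F=\{i:\operatorname{dist}(sw_i/Q,\mathbb Z)\ge1/4\}$, a set that depends only on $s$. We have $|\zeta_i|\ge1/4$ on $F$ and $\|\zeta\|\le2R$, so $|F|\le4\beta$.

If $i\notin I$, then $|\zeta_i|<3/4$. If also $i\notin F$, then $\zeta_i$ is at distance less than $1/4$ from an integer, and that integer must be $0$. So $s$ determines $\zeta_i$ for every $i\notin I\cup F$. There are at most $5\beta$ other coordinates. Each lies in $[-1,1]$ and is prescribed modulo $1$, so each has at most three possible values.

The good pairs therefore produce at most $2Q\,e^{3\beta}3^{5\beta}$ different sums in $S+S$. By Cauchy–Schwarz, the number of solutions of $s_1+s_2=s_3+s_4$ in $S$ is at least
$$\frac{(|S|^2/2)^2}{2Q\,e^{3\beta}3^{5\beta}}\ge2^{-O(k)}|S|^3.$$
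By (A) and then (B), some $S'\subseteq S$ with $|S'|\ge2^{-O(k)}Q$ generates a subgroup $\Gamma\subseteq\mathbb Z^{1+N}$ of rank $O(k)$.

**Step 3: passing to a sublattice of small determinant.** Consider the invertible linear map
$$\Phi(j,z)=(j/Q,\ jw/Q-z).$$
The points of $\Phi(S')$ have squared norm at most $1+R^2=O(k)$. Hence $\rho(\Phi(\Gamma))\ge2^{-O(k)}Q$. By Lemma 5, some subgroup $\Gamma'\subseteq\Gamma$ satisfies
$$\det\Phi(\Gamma')\le K/Q,$$
where $K=2^{O(k)}\ge1$ depends only on $k$. Now fix $Q>K(1+\|w\|)$.

Let $L=\{z:(0,z)\in\Gamma'\}$, $U=\operatorname{span}L$ and $\Delta=\det L$. Then $L$ has rank $O(k)$. Every sublattice of $\mathbb Z^N$ has determinant at least $1$, because its Gram determinant is a positive integer. Since $K/Q<1$, it follows that $\Gamma'\ne\{0\}\times L$. So $\Gamma'$ is generated by $\{0\}\times L$ and one vector $(j,z)$ with $j\ge1$. The determinant bound becomes
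$$\Delta\sqrt{j^2+\operatorname{dist}(jw-Qz,U)^2}\le K.\tag{2}$$
In particular $\Delta\le\Delta j\le K$.

Suppose that $z\notin U$. Then $\Delta\operatorname{dist}(z,U)=\det(L+\mathbb Zz)\ge1$, and so
$$\Delta\operatorname{dist}(jw-Qz,U)\ge Q-\Delta j\|w\|\ge Q-K\|w\|>K.$$
This contradicts (2). Hence $z\in U$, and (2) gives $\operatorname{dist}(w,U)\le K$. ∎

## 4. Vertices in type space

In this section $A$ is an integer $D\times N$ matrix of rank $D\ge1$, and $\Delta^2=\det AA^T$. A *type* is a vector $Ay\in\mathbb Z^D$ with $y\in\{\pm1\}^N$. The types span $\mathbb R^D$.

We first enclose all types in a small ellipsoid. The construction is a variant of Lewis's weights for zonotopes.

**Lemma 6.** There is a positive definite matrix $G\succeq AA^T$ with $\det G\le\Delta^4$ such that $p^TG^{-1}p\le D$ for every type $p$.

*Proof.* Delete the zero columns of $A$ and call the others $a_i$. Let $\Pi=A^T(AA^T)^{-1}A$ and $c_i=\Pi_{ii}$. As $\Pi$ is an orthogonal projection of rank $D$, we have $0<c_i\le1$ and $\sum_ic_i=D$. Put
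$$G=\sum_ia_ia_i^T/c_i\succeq AA^T.$$
For a type $p$ and any $b\in\mathbb R^D$, Cauchy–Schwarz gives
$$(b\cdot p)^2\le\Big(\sum_i|b\cdot a_i|\Big)^2\le D\,b^TGb.$$
Taking $b=G^{-1}p$ yields $p^TG^{-1}p\le D$.

For a set $B$ of $D$ columns, Hadamard's inequality gives
$$(\det A_B)^2/\Delta^2=\det\Pi_{B,B}\le\prod_{i\in B}c_i.$$
By Cauchy–Binet, $\det G=\sum_B(\det A_B)^2/\prod_{i\in B}c_i$, and each term is at most $\Delta^2$. The minors are integers and $\sum_B(\det A_B)^2=\Delta^2$, so at most $\Delta^2$ terms are nonzero. ∎

For a positive definite matrix $H$ write $|p|_H=\sqrt{p^THp}$.

**Lemma 7.** Suppose that $\mathbb Z^D$ contains $D$ linearly independent vectors of $H$-norm at most $r$. Then for every $R\ge0$,
$$\#\{p\in\mathbb Z^D:|p|_H\le R\}\le\frac{5^D\,(R/\sqrt D+r/2)^D}{\sqrt{\det H}}.$$

*Proof.* Round successively along the Gram–Schmidt directions of the given vectors. This shows that every point of $\mathbb R^D$ is within $H$-distance $r\sqrt D/2$ of $\mathbb Z^D$. So the $H$-Voronoi cells of the counted points lie in the $H$-ball of radius $R+r\sqrt D/2$. These cells have volume $1$ and disjoint interiors. The unit $H$-ball has volume at most $(5/\sqrt D)^D/\sqrt{\det H}$. ∎

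Cramer's rule would bound a vertex with a factor of about $D^{D/2}$. In the next estimate, the exponent depends instead on the probability of a slab. This is what produces the constant $\frac12$ in Theorems 1 and 2.

**Proposition 8.** Let $b\in\mathbb R^D$, $T>0$ and $\kappa\ge0$. Suppose that

1. the types $p$ with $|b\cdot p|\le T$ span $\mathbb R^D$, and
2. $\Pr[|b\cdot Ay|\le T]\ge2^{-\kappa}$.

Then $\|A^Tb\|\le11^D\Delta^2(4D)^{\kappa/2}\,T$.

*Proof.* Take $G$ from Lemma 6 and put $H=G^{-1}+bb^T/T^2$. Then
$$\det H=\frac{1+b^TGb/T^2}{\det G}\ge\frac{\|A^Tb\|^2}{T^2\Delta^4}.\tag{3}$$
Every type in the slab $|b\cdot p|\le T$ has $|p|_H\le\sqrt{D+1}\le r$, where $r=\sqrt{2D}$. By hypothesis 1, Lemma 7 applies with this $r$.

Choose $M=2^m$, with $m\ge0$ an integer, such that $\sqrt D\le M<2\sqrt D$. Take independent cube points $y^{(0)},\dots,y^{(m-1)}$ and put
$$Y=\sum_{j=0}^{m-1}2^jy^{(j)}.$$
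The coordinates of $Y$ are independent, and each is uniform on a set of $M$ integers. Fix $D$ linearly independent columns of $A$, and condition on the coordinates of $Y$ outside these columns. This shows that $\Pr[AY=p]\le M^{-D}$ for every $p$.

By hypothesis 2, with probability at least $2^{-\kappa m}=M^{-\kappa}$ all the types $Ay^{(j)}$ lie in the slab. In that case $|AY|_H\le Mr$. So at least $M^{D-\kappa}$ integer points have $H$-norm at most $Mr$. Lemma 7 gives
$$M^{D-\kappa}\le\frac{5^D\big(\sqrt2M+\sqrt{2D}/2\big)^D}{\sqrt{\det H}}\le\frac{(11M)^D}{\sqrt{\det H}}.$$
Hence $\sqrt{\det H}\le11^DM^\kappa\le11^D(4D)^{\kappa/2}$. Now apply (3). ∎

### Proof of Theorem 4

Take $L$ from Theorem 3, with $\theta=0$. If $L=0$, take $u=w$. Otherwise let the rows of $A$ be a basis of $L$. Then
$$w=A^Ta+e,\qquad D=O(k),\qquad\Delta\le2^{O(k)},\qquad\|e\|\le2^{O(k)}$$
for some $a\in\mathbb R^D$ and $e\in\mathbb R^N$. Put $s=\|e\|\sqrt{2(\ell+1)}$ and $T=s+1$. By Hoeffding's inequality,
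$$\Pr[|e\cdot y|>s]\le2^{-\ell}.\tag{4}$$

Let $P$ be the polyhedron of all $b\in\mathbb R^D$ that satisfy, for every type $p$,
$$\begin{cases}b\cdot p=a\cdot p&\text{if }|a\cdot p|\le T,\\ b\cdot p\ge T&\text{if }a\cdot p>T,\\ b\cdot p\le-T&\text{if }a\cdot p<-T.\end{cases}$$
It contains $a$. It contains no line, because the types span $\mathbb R^D$. So it has a vertex $b$.

The types whose constraints are tight at $b$ span $\mathbb R^D$, and each satisfies $|b\cdot p|\le T$. Next, if $|w\cdot y|\le1$ and $|e\cdot y|\le s$, then $|a\cdot Ay|\le T$, and hence $|b\cdot Ay|\le T$. This event has probability at least $2^{-k}-2^{-\ell}\ge2^{-k-1}$. So Proposition 8 applies with $\kappa=k+1$. The vector $u=A^Tb+e$ therefore satisfies
$$\|u\|\le11^D\Delta^2(4D)^{(k+1)/2}T+\|e\|\le2^{O(k)}k^{k/2}\sqrt\ell.$$

Suppose that $|e\cdot y|\le s$.

* If $|a\cdot Ay|\le T$, then $u\cdot y=w\cdot y$.
* If $a\cdot Ay>T$, then $u\cdot y$ and $w\cdot y$ are both at least $T-s=1$.
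* If $a\cdot Ay<-T$, then both are at most $-1$.

In each case the clipped values agree, and (4) finishes the proof. ∎

## 5. Small weights and stability

Let $f(x)=\operatorname{sign}(w\cdot\bar x)$ and $N=n+1$. After a small increase of $w_0$, we may assume that $w\cdot\bar x\ne0$ for all $x$. Multiplying $\bar x$ by an independent random sign gives a uniform point $y\in\{\pm1\}^N$. The events in Theorem 4 and in Hoeffding's inequality are invariant under $y\mapsto-y$. So both results apply with $\bar x$ in place of $y$.

### The upper bound in Theorem 1

Rescale $w$ so that
$$\Pr[|w\cdot\bar x|<1]\le2^{-k-2}\le\Pr[|w\cdot\bar x|\le1].$$
Apply Theorem 4 with $k+2$ in place of $k$ and with $\ell=k+3$. We obtain $u$ with $\|u\|\le2^{O(k)}k^{k/2}$ such that $f(x)\,u\cdot\bar x\ge1$ outside an event of probability at most $2^{-k-2}+2^{-k-3}$.

Put $\lambda=\sqrt{N(k+2)}$, and round $\lambda u$ to a nearest integer vector $v$. Then $\|v-\lambda u\|^2\le N/4$, so
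$$\Pr[|(v-\lambda u)\cdot\bar x|\ge\lambda]\le2e^{-2(k+2)}\le2^{-k-1}.$$
Hence $\operatorname{sign}(v\cdot\bar x)$ differs from $f$ with probability at most $2^{-k}$. Finally,
$$\|v\|\le\lambda\|u\|+\sqrt N/2\le2^{O(k)}k^{k/2}\sqrt n.\qquad∎$$

### The lower bound in Theorem 2

Let $g$ take values in $[-1,1]$, and suppose that $\varepsilon=d(f,g)\ge2^{-k}$. Put $h=|f-g|/2$. Then $0\le h\le1$, $\mathbb Eh=\varepsilon$ and $f-g=2hf$.

Rescale $w$ so that $1$ is a median of $|w\cdot\bar x|$ under the density $h/\varepsilon$. Then
$$\mathbb E\big[h\,\mathbf 1_{|w\cdot\bar x|\ge1}\big]\ge\varepsilon/2,\qquad\Pr[|w\cdot\bar x|\le1]\ge\varepsilon/2\ge2^{-k-1}.$$
Apply Theorem 4 with $k+1$ in place of $k$ and with $\ell=C'k^2$. If the absolute constant $C'$ is large enough, the resulting $u$ satisfies
$$\|u\|\le2^{O(k)}k^{k/2},\qquad(1+\|u\|)\,2^{-\ell/2}\le\varepsilon/4.$$

Let $B$ be the event that the clipped values differ. Outside $B$ we have $f(x)\,u\cdot\bar x\ge\mathbf 1_{|w\cdot\bar x|\ge1}$. Since $\Pr[B]\le2^{-\ell}$ and $\mathbb E(u\cdot\bar x)^2=\|u\|^2$, Cauchy–Schwarz gives
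$$\mathbb E[hf\,(u\cdot\bar x)]\ge\frac\varepsilon2-\mathbb E\big[\mathbf 1_B(1+|u\cdot\bar x|)\big]\ge\frac\varepsilon2-(1+\|u\|)2^{-\ell/2}\ge\frac\varepsilon4.$$
Therefore
$$\|u\|\,\|\chi(f)-\chi(g)\|\ge u\cdot(\chi(f)-\chi(g))=2\,\mathbb E[hf\,(u\cdot\bar x)]\ge\varepsilon/2.$$
This gives $\|\chi(f)-\chi(g)\|\ge2^{-O(k)}k^{-k/2}$. ∎

## 6. Matching examples

We first restate (D) for real weights. Suppose that $u\in\mathbb R^{m+1}$ satisfies $\varphi_m(x)\,u\cdot\bar x\ge1$ for all $x$. Rounding $(m+2)u$ to an integer vector changes each value by at most $(m+1)/2$, so all signs are strictly preserved. Thus there are numbers $B_m\ge m^{m/2}2^{-O(m)}$ such that
$$\varphi_m(x)\,u\cdot\bar x\ge1\ \text{ for all }x\quad\Longrightarrow\quad\max_{i\ge1}|u_i|\ge B_m.\tag{5}$$

### The lower bound in Theorem 1

The earlier lower bound was the maximum of a term in $n$ and a term in $\varepsilon$. To obtain their product, we place $\varphi_m$ and a majority function in two subcubes of one halfspace.

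Put $m=k-5$, and let $n'$ be the largest odd integer at most $n-m-1$. Then $n'\ge n-k+3\ge n/k$. The quantity $W(n,\varepsilon)$ is nondecreasing in $n$, because an approximator can be restricted to the better value of an irrelevant variable. So it suffices to use $m+1+n'$ variables.

Let $w$ represent $\varphi_m$ with $w\cdot\bar x\ne0$ for all $x$, and fix $x^\circ\in\{\pm1\}^m$. For $x\in\{\pm1\}^m$, $s\in\{\pm1\}$ and $z\in\{\pm1\}^{n'}$ define
$$f(x,s,z)=\operatorname{sign}\Big(w\cdot\bar x-\frac{1+s}2\,w\cdot\overline{x^\circ}+\eta\sum_iz_i\Big).$$
For small enough $\eta>0$ we have
$$f(x,-1,z)=\varphi_m(x),\qquad f(x^\circ,1,z)=\operatorname{Maj}(z).$$

Let $g$ be a halfspace with integer weights and $d(f,g)\le2^{-k}$. For each fixed $(x,s)$, its probability of error over $z$ is at most $2^{m+1-k}=1/16$. Let $v'$ be its vector of weights on $z$, let $I$ be the support of $v'$, and put $\sigma=\|v'\|\ge\sqrt{|I|}$.

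The function $g(x^\circ,1,\cdot)$ depends only on the coordinates in $I$ and has correlation at least $7/8$ with majority. Majority is symmetric and has mean zero. For each $j\ge1$, at most a fraction $|I|/n'$ of the $j$-element sets lie in $I$. By Cauchy–Schwarz and Parseval,
$$(7/8)^2\le\sum_{S\subseteq I}\widehat{\operatorname{Maj}}(S)^2\le|I|/n'.$$
Hence $\sigma\ge\frac78\sqrt{n'}$.

The variable $Z=v'\cdot z$ is symmetric, with $\mathbb EZ^2=\sigma^2$ and $\mathbb EZ^4\le3\sigma^4$. By the Paley–Zygmund inequality,
$$\Pr[Z>\sigma/2]=\Pr[Z<-\sigma/2]\ge3/32>1/16.$$
Write $g(x,-1,z)=\operatorname{sign}(u\cdot\bar x+Z)$, where $u_1,\dots,u_m$ are the weights of $g$ on $x$. If $\varphi_m(x)\,u\cdot\bar x<\sigma/2$ for some $x$, then the probability of error at $(x,-1)$ exceeds $1/16$. So $\varphi_m(x)\,u\cdot\bar x\ge\sigma/2$ for all $x$. By (5),
$$\max_{i\ge1}|u_i|\ge\sigma B_m/2\ge2^{-O(k)}k^{k/2}\sqrt n.\qquad∎$$

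### The upper bound in Theorem 2

Let $q$ be the point of least norm in the convex hull of the vectors $\varphi_k(x)\bar x$. These vectors lie in an open halfspace whose boundary contains the origin, so $q\ne0$. The vector $q/\|q\|^2$ satisfies the hypothesis of (5). Hence $\|q\|\le1/B_k$. By continuity, there is a probability distribution $\alpha$ on $\{\pm1\}^k$, with dyadic rational values, such that
$$\Big\|\sum_x\alpha(x)\varphi_k(x)\bar x\Big\|\le2/B_k.$$

For large $t$, choose sets $S_x=-S_x\subseteq\{\pm1\}^t$ of density $\alpha(x)$. Put $f(x,z)=\varphi_k(x)$. Let $g(x,z)=-f(x,z)$ if $z\in S_x$, and $g(x,z)=f(x,z)$ otherwise. Then $d(f,g)=2^{-k}$. Since the sets $S_x$ are symmetric, $f$ and $g$ have the same Chow parameters in the coordinates $z$. Therefore
$$\|\chi(f)-\chi(g)\|=2^{1-k}\Big\|\sum_x\alpha(x)\varphi_k(x)\bar x\Big\|\le2^{O(k)}k^{-k/2}.\qquad∎$$

## 7. Two consequences

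**Corollary 9 (Chow parameters problem).** Let $\varepsilon=2^{-k}$ with $k\ge1$ an integer. Given the Chow parameters of a halfspace $f$ to Euclidean accuracy $\eta=2^{-Ck}k^{-k/2}$, a randomized algorithm finds, with probability at least $2/3$, a halfspace within distance $\varepsilon$ of $f$. It runs in time
$$\tilde O(n^2)\,(1/\varepsilon)^{2\log\log(1/\varepsilon)+O(1)}.$$

The previous bound was $\tilde O(n^2)(1/\varepsilon)^{O(\log^2(1/\varepsilon))}$ [3].

*Proof.* By [3, Theorem 10], from such input one can find, in time $\tilde O(n^2\eta^{-4})$ and with probability at least $2/3$, a function $g(x)=\operatorname{clip}(v\cdot\bar x)$ with $\|\chi(f)-\chi(g)\|\le6\eta$. For large $C$, Theorem 2 gives $d(f,g)<\varepsilon/2$. Wherever $\operatorname{sign}g\ne f$ we have $|f-g|\ge1$. So $d(f,\operatorname{sign}g)\le\varepsilon$. ∎

**Corollary 10 (number of subset sums).** Let $k\ge1$ and $w\in\mathbb R^N$. If $\Pr[w\cdot y=\theta]\ge2^{-k}$ for some $\theta$, then $w\cdot y$ takes at most $2^{O(k)}$ values.

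Jain, Sah and Sawhney [12] proved the bound $2^{O(\sqrt{kN})}$, improving on [11], and conjectured $2^{2k}$. The corollary gives the conjectured linear exponent, but not the constant $2$.

*Proof.* We may assume $w\ne0$. Apply Theorem 3 to $(\lambda w,\lambda\theta)$ and let $\lambda\to\infty$. Sublattices of $\mathbb Z^N$ with determinant at most $2^{Ck}$ have only finitely many different spans, because their Plücker coordinates are bounded integers. Hence $w=A^Ta$ for some integer matrix $A$ with $D=O(k)$ and $\Delta\le2^{O(k)}$. The value $w\cdot y$ depends only on the type $Ay$.

Take $G$ from Lemma 6 and put $H=G^{-1}$. Every type has $H$-norm at most $\sqrt D$. Every column of $A$ has $H$-norm at most $1$, since $G\succeq AA^T$. By Lemma 7, there are at most $(15/2)^D\Delta^2=2^{O(k)}$ types. ∎
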